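\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}

\newcommand{\K}{\mathrm{K}}
\newcommand{\Kr}{\widetilde{\mathrm{K}}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\LT}{L_{T(n+1)}}
\newcommand{\BPn}{\mathrm{BP}\langle n\rangle}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Perf}{Perf}
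\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\sk}{sk}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Bott Stability and Procyclic Descent\\ in Chromatic Algebraic K-Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ausoni and Rognes conjectured that the algebraic K-theory of a suitably finite $K(n)$-local commutative ring spectrum, with coefficients of type $n+1$, is $v_{n+1}$-periodic in high degrees.
We prove this up to bounded torsion, at every height $n\geq 1$ and every prime.
That is, in high degrees the map to the periodization is split surjective, and a fixed power of $v_{n+1}$ kills its kernel.
This applies to the $K(n)$-local sphere and all of its finite Galois extensions, to $\mathrm{TMF}$, to singular rings such as $E_n^{BG}$, and to smooth and proper algebras over any of these.
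We also show that $T(n+1)$-localized K-theory satisfies descent along every descendable profinite Galois extension, once the trivial subgroup is replaced by the family of procyclic subgroups.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

\subsubsection{Redshift and Quillen--Lichtenbaum}

Algebraic K-theory carries ring spectra of chromatic height $n$ to spectra of height at most $n+1$ \cite{CMNN,LMMT}.
Its top layer $\LT\K$ has excellent formal properties.
It satisfies descent for $\pi$-finite $p$-groups \cite{CMNN,BMCSY}, and it is the top layer of the higher semiadditive K-theory of Ben-Moshe--Schlank \cite{BMS}.
It is much less clear how much of this layer is seen by the K-groups themselves.
Let $F$ be a finite spectrum of type $n+1$, with a $v_{n+1}$-self map $v$.

\begin{conj}[Ausoni--Rognes \cite{AR08}]\label{conj-ql}
Let $R$ be a suitably finite $K(n)$-local commutative ring spectrum, such as a finite Galois extension of $\Sph_{K(n)}$.
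Then $F_j\K(R)\to v^{-1}F_j\K(R)$ is an isomorphism for $j\gg0$.
\end{conj}

This is the higher height Quillen--Lichtenbaum conjecture.
The property it asserts has been established for topological K-theory \cite{AR02,BM,AKAR}, for $\Sph_{K(1)}$ at $p\geq5$ \cite[Theorem E]{BHLS}, for Morava K-theory \cite{AKHW}, and for truncated Brown--Peterson spectra \cite{HW,AK}.
We shall use the last case.

\begin{thm}[{Hahn--Wilson \cite[Theorem B]{HW}}]\label{hw}
There is an $\mathbb{E}_3$-form of $\BPn$ such that $V\otimes\K(\BPn)$ is bounded above for every finite spectrum $V$ of type $n+2$.
\end{thm}

These results apply trace methods to a regular model of the ring that is connective, or $(-1)$-connective as in \cite{Levy}.
No such model is known for a general Galois extension of $\Sph_{K(n)}$, or even for a general higher real K-theory.

\subsubsection{Bott Stability}

At height $0$, two results preceded the solution of the conjecture.
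Dwyer--Friedlander--Snaith--Thomason \cite{DFST} proved that the comparison map is eventually surjective.
Thomason \cite{Tho86} proved that a fixed power of the Bott element kills its kernel, and called this \emph{Bott stability}.
Our first main result gives both at all positive heights.

Call an $L_n$-local commutative ring spectrum \emph{quasi-finite} if it maps to a finite product of Lubin--Tate spectra, by a map that is descendable modulo a finite spectrum of type $n$ (see Definition~\ref{def-qf}).
No regularity is required.
Examples are $L_n\Sph$, the fixed points $E_n^{hH}$ for every closed subgroup $H$ of the Morava stabilizer group, $\mathrm{TMF}_{(p)}$, and the cochain algebras $E_n^{BG}$ and $\Sph_{K(n)}^X$ for $G$ a finite group and $X$ a finite complex.

\begin{theorem}[Theorem~\ref{main}]\label{thmA}
Let $n\geq1$, let $p$ be any prime, and let $R$ be quasi-finite.
Let $D$ be $R$, or any smooth and proper $R$-algebra.
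There is an integer $k$ such that for all $j\gg0$ the map
$$F_j\K(D)\longrightarrow v^{-1}F_j\K(D)$$
is split surjective, and its kernel is killed by $v^k$.
\end{theorem}

In particular, the surjectivity half of Conjecture~\ref{conj-ql} holds for every finite Galois extension of $\Sph_{K(n)}$.
We fall short of the full conjecture, as we do not show that the kernel vanishes.
Our method also does not reach the telescopic sphere.

\begin{question}
Does the $v^k$-torsion summand vanish in high degrees for every finite Galois extension of $\Sph_{K(n)}$?
Does Theorem~\ref{thmA} hold for $\Sph_{T(n)}$?
\end{question}

\subsubsection{Profinite Descent}

At height $0$, the target of the comparison map is computed by Thomason's descent theorem \cite{Tho85}.
The direct analogue along the Lubin--Tate extension is false.
Burklund--Hahn--Levy--Schlank \cite{BHLS} showed that $\LT\K$ fails descent along $\mathbb{Z}_p$-extensions, and in this way disproved the telescope conjecture.
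Our second main result says that procyclic groups are the only source of such failures.

For a profinite group $G$, let $\cX$ be the profinite $G$-set assembled from the orbits $G/\overline{\langle g\rangle}$, for $g\in G$.
A $G$-Galois extension $R\to B$ attaches a ring $B(X)$ to each profinite $G$-set $X$.
Thus $B(\cX)$ is the ring of continuous sections of the family $g\mapsto B^{h\overline{\langle g\rangle}}$.

\begin{theorem}[Theorem~\ref{descent}]\label{thmB}
Let $n\geq 1$, let $G$ be any profinite group, and let $R\to B$ be a descendable $T(n)$-local $G$-Galois extension, for example $\Sph_{K(n)}\to E_n$.
Then
$$\LT\K(R)\xrightarrow{\ \sim\ }\Tot\LT\K\big(B(\cX^{\bullet+1})\big).$$
After tensoring with $F$, the descent spectral sequence has a horizontal vanishing line at a finite page.
\end{theorem}

For discrete groups, assembly with respect to cyclic subgroups is treated in \cite{CMNN,LMMT}.
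The point of Theorem~\ref{thmB} is a bound that is uniform over all finite quotients of $G$.

\subsubsection{Resolutions by Tensor Algebras}

Both theorems come from one observation.
By \cite{LMMT}, the functor $\LT\K$ preserves sifted colimits of rings when $n\geq1$.
This was applied to $\pi$-finite descent in \cite{BMCSY}, following a suggestion of Mathew.
We apply it to the \emph{zero} ring.
Given a descendable $R$-algebra $B$, we resolve $0$ by tensor algebras over $R$ on $B$-modules.
The resolution begins with $R$, and a $v$-power multiple of the unit of $\K(R)$ must die on a finite skeleton.
Hence, up to a fixed power of $v$, the spectrum $F\otimes\K(R)$ is a retract of a finite extension of K-theories of tensor algebras over $B$.

Taking $B$ to be a Galois extension gives Theorem~\ref{thmB}.
For Theorem~\ref{thmA} we take $B$ to be a product of copies of Morava K-theory $Q=E_n/\mm$.
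Tensor algebras over $Q$ have regular connective models however singular $R$ is, and for them we prove the full conjecture.

\begin{theorem}[Theorem~\ref{free-ql}]\label{thmC}
There is an open subgroup $U$ of the Morava stabilizer group such that, for every $s$ and every $E_n^{hU}$-linear $Q^s$-bimodule $N$, the spectrum $(F/v)\otimes\K(T_{Q^s}(N))$ is bounded above.
\end{theorem}

The passage from $E_n$-linear to $E_n^{hU}$-linear bimodules is inspired by the asymptotic constancy arguments of \cite{BHLS}.
A related passage from $\BPn$ to finite levels of the Lubin--Tate tower appears in \cite{Ben}.

\subsection{Organization}

In Section~\ref{sec-res}, we introduce Bott stable spectra and construct the resolutions.
In Section~\ref{sec-desc}, we prove procyclic descent.
In Section~\ref{sec-free}, we study tensor algebras over Morava K-theory by trace methods.
In Section~\ref{sec-main}, we descend Bott stability along finite Galois extensions and prove Theorem~\ref{thmA}.

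\subsection{Conventions}

We fix a prime $p$ and a height $n\geq1$.

\begin{enumerate}
\item A ring is an $\mathbb{E}_1$-ring spectrum, and a commutative ring is an $\mathbb{E}_\infty$-ring spectrum. K-theory is nonconnective.
\item $M$ is a finite $p$-local spectrum of type $n$, and $F$ is one of type $n+1$, with a $v_{n+1}$-self map $v\colon\Sigma^dF\to F$. We put $V=F/v$ and $F_jX=\pi_j(F\otimes X)$.
\item For an $A$-bimodule $N$, we write $T_A(N)=\bigoplus_{w\geq0}N^{\otimes_Aw}$, and $\Kr(T_A(N))$ for the complement of the summand $\K(A)$. If $A$ is an $R$-algebra, an \emph{$R$-linear} bimodule is a module over $A\otimes_RA^{\op}$.
\item $E$ is the Lubin--Tate spectrum of the height $n$ Honda formal group over a finite field $\FF\supseteq\FF_{p^n}$, and $\mm\subset\pi_0E$ is the maximal ideal. Its automorphism group is $\GG=S\rtimes\mathrm{Gal}(\FF/\FF_p)$, and $S_1\subseteq S$ is the pro-$p$ Sylow subgroup. The fixed points $E^{hH}$ are those of \cite{DH}.
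\item We put $e=\tau_{\geq0}E$, and fix an $E$-algebra structure on $Q=E/\mm$.
\end{enumerate}

\section{Resolutions by Tensor Algebras}\label{sec-res}

This section contains the formal part of the argument.
Its main result is Proposition~\ref{principle}, which is used in both Theorem~\ref{descent} and Theorem~\ref{main}.
We rely on the following facts, the second of which is \cite[Corollary 4.31]{LMMT}.

\begin{thm}[\cite{LMMT,CMNN}]\label{purity}
For $n\geq1$, the functor $\LT\K$ from rings to $T(n+1)$-local spectra
\begin{enumerate}
\item inverts $(T(n)\oplus T(n+1))$-equivalences,
\item preserves sifted colimits, and
\item agrees with $\LT\TC$ on connective rings.
\end{enumerate}
\end{thm}

\subsection{Bott Stable Spectra}

\begin{defn}
A spectrum $X$ is \emph{Bott stable} if there is an integer $k$ such that $v^k$ annihilates the kernel and the cokernel of $F_jX\to v^{-1}F_jX$ for all $j\gg0$.
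\end{defn}

\begin{lem}\label{bott-basic}
Bott stable spectra form a thick subcategory, which contains every $X$ with $V\otimes X$ bounded above.
If $X$ is Bott stable, then $F_jX\to v^{-1}F_jX$ is split surjective for $j\gg0$.
\end{lem}

\begin{proof}
Let $\Gamma X$ be the fiber of $F\otimes X\to v^{-1}F\otimes X$.
Then $X$ is Bott stable if and only if a fixed power of $v$ kills $\pi_j\Gamma X$ for $j\gg0$, and this is a thick condition.
The spectrum $\Gamma X$ is a filtered colimit of finite extensions of desuspensions of $V\otimes X$.
It is therefore bounded above if $V\otimes X$ is.

Let $X$ be Bott stable and $j\gg0$.
For $y\in v^{-1}F_jX$, the class $v^{-k}y=v^k(v^{-2k}y)$ lifts to $F_{j-kd}X$.
So $v^kF_{j-kd}X$ surjects onto $v^{-1}F_jX$.
It also injects: if $v^kx$ is $v$-power torsion then so is $x$, whence $v^kx=0$.
\end{proof}

\begin{lem}\label{retract}
Let $Z_0\to Z_1\to\cdots$ be a sequence of spectra over $Z$, such that $\colim Z_q\to Z$ is a $T(n+1)$-equivalence, and let $z\in\pi_0Z$.
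\begin{enumerate}
\item For some $k$ and $q$, the map $v^k\otimes z$ lifts to a map $\sigma\colon\Sigma^{kd}F\to F\otimes Z_q$.
\item Let $X\otimes Z\to X$ be a map restricting to the identity along $z$. If each $X\otimes Z_q\to X$ factors through a Bott stable spectrum, then $X$ is Bott stable.
\end{enumerate}
\end{lem}

\begin{proof}
The map $\colim_q[F,F\otimes Z_q]_*\to[F,F\otimes Z]_*$ is an isomorphism after inverting $v$, which gives (1).

For (2), note that $\sigma$ factors through $F\otimes Z'$ for a finite spectrum $Z'$.
It therefore commutes with some power of $v$, by the periodicity theorem \cite{HS}.
We get a Bott stable $X'$ and maps
$$F_*X\xrightarrow{\ f\ }F_{*+kd}X'\xrightarrow{\ g\ }F_{*+kd}X,\qquad gf=v^k,$$
commuting with that power.
Choose $l$ such that $v^l$ commutes with $f$ and $g$ and witnesses the Bott stability of $X'$.
If $x$ is a $v$-power torsion class of high degree, then $v^lf(x)=0$, so $v^{k+l}x=0$.
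If $y\in v^{-1}F_*X$ has high degree, then $v^lf(y)$ lifts to $F_*X'$, so $v^{k+l}y$ lifts to $F_*X$.
\end{proof}

Taking $Z_q=0$, we see that every module over a $T(n+1)$-acyclic ring is Bott stable.

\subsection{Covers}

\begin{defn}
Let $R$ be an $L_n^f$-local commutative ring.
An $R$-algebra $B$ is a \emph{cover} if $R\otimes M$ lies in the thick subcategory of $R$-modules generated by the left $B$-modules.
\end{defn}

By the thick subcategory theorem this does not depend on $M$.
Covers are closed under base change and composition.
After tensoring with $\End(M)$, we may restrict to generators that are $T(n)$-local, so the condition is unchanged by $T(n)$-localizing $R$ and $B$.
In particular, a map that is $T(n)$-locally descendable in the sense of \cite{Mat} is a cover.
So are the maps $R\to R\otimes\End(M)$ and $E\to Q$.

Fix a cover $R\to B$.
The functor $P\mapsto T_R(P)$ from left $B$-modules to $R$-algebras has the right adjoint $\hom_R(B,-)$.
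For an $R$-algebra $D$, let $A_\bullet(D)\to D$ be the simplicial resolution given by this adjunction.
Each $A_q(D)$ is the tensor algebra over $R$ on a $B$-module.

\begin{lem}\label{resolution}
For all $R$-algebras $D$ and $D'$, the map
$$|\K(D'\otimes_RA_\bullet(D))|\longrightarrow\K(D'\otimes_RD)$$
is a $T(n+1)$-equivalence.
\end{lem}

\begin{proof}
Consider the $R$-modules $P$ for which $|\hom_R(P,A_\bullet(D))|\to\hom_R(P,D)$ is an equivalence.
They form a thick subcategory.
It contains every $B$-module, since the resolution splits after applying the right adjoint.
Hence it contains $R\otimes M$, and $|A_\bullet(D)|\to D$ is an equivalence after tensoring with the dual of $M$.
The same then holds for $|D'\otimes_RA_\bullet(D)|\to D'\otimes_RD$, which is thus a $(T(n)\oplus T(n+1))$-equivalence.
Now apply Theorem~\ref{purity}.
\end{proof}

For the zero ring we have $A_0(0)=T_R(0)=R$.
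We define functors of an $R$-algebra $D$ by
$$Z_q(D)=\fib\big(\K(D)\to\sk_q\K(D\otimes_RA_\bullet(0))\big).$$

\begin{prop}\label{principle}
Let $R\to B$ be a cover.
\begin{enumerate}
\item Each $Z_q$ lies in the thick subcategory generated by the functors $D\mapsto\Kr(D\otimes_RT_R(P))$, for $B$-modules $P$.
\item The map $\colim Z_q(R)\to\K(R)$ is a $T(n+1)$-equivalence.
\item For some $q$, the functor $v^{-1}F\otimes\K(-)$ is a retract of $v^{-1}F\otimes Z_q(-)$.
\end{enumerate}
\end{prop}

\begin{proof}
For $i\geq1$, the $i$-th layer of the skeleton filtration of a simplicial spectrum $X_\bullet$ is a shift of a natural retract of $X_i/X_0$.
This gives (1).
Part (2) is Lemma~\ref{resolution} for the zero ring.
For (3), apply Lemma~\ref{retract}(1) to the unit of $\K(R)$.
The lift $\sigma$ and the natural pairing $Z_q(R)\otimes\K(D)\to Z_q(D)$ factor the self map $v^k$ of $F\otimes\K(D)$ through $F\otimes Z_q(D)$.
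It remains to localize at $T(n+1)$.
\end{proof}

\subsection{K-Theory of Tensor Algebras}

We record two standard properties, with proofs.
The first goes back in the discrete case to \cite{DKR}.

\begin{lem}\label{rotation}
Let $B$ be an $R$-algebra and $P$ a left $B$-module.
Naturally in the $R$-algebra $D$,
$$\Kr(D\otimes_RT_R(P))\simeq\Kr\big(D\otimes_RT_B(P\otimes_RB)\big).$$
\end{lem}

\begin{proof}
View $P$ as a $(B,R)$-bimodule and $B$ as an $(R,B)$-bimodule, and form the path algebra $\Pi=T_{R\times B}(P\oplus B)$.
Let $\epsilon$ be the idempotent of the vertex $R$, so that $\epsilon\Pi\epsilon=T_R(P)$.
The map $\Pi\epsilon\otimes_{\epsilon\Pi\epsilon}\epsilon\Pi\to\Pi$ is the inclusion of the paths through this vertex, and its cofiber is $B$.
We get a localization sequence
$$\Perf(T_R(P))\to\Perf(\Pi)\to\Perf(B),$$
split by the map $R\times B\to\Pi$.
Thus $\Kr(T_R(P))\simeq\Kr(\Pi)$.
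The other vertex gives $\Kr(T_B(P\otimes_RB))\simeq\Kr(\Pi)$.
Both sequences are $R$-linear, so they may be tensored with $D$.
\end{proof}

Let $N=\bigoplus_{i\in I}N_i$ be a finite sum of $A$-bimodules.
For a word $\omega=i_1\cdots i_w$, put $N_\omega=N_{i_1}\otimes_A\cdots\otimes_AN_{i_w}$.

\begin{lem}\label{necklace}
Let $\omega$ run over representatives for the rotation classes of nonempty words that are not proper powers.
The inclusions of rings induce a $T(n+1)$-equivalence
$$\bigoplus_\omega\Kr(T_A(N_\omega))\longrightarrow\Kr(T_A(N)).$$
\end{lem}

\begin{proof}
By Theorem~\ref{purity}, we may replace $A$ and the $N_i$ by their connective covers, and then $\K$ by $\TC$.
The functor $\TC/p$ preserves sums of connective cyclotomic spectra \cite{CMM}, so it suffices to have an equivalence on reduced $\THH$.
For $T_A(N)$, this is
$$\bigoplus_{w\geq1}\mathrm{Ind}_{C_w}^{S^1}\THH(A;N^{\otimes_Aw}).$$
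Expanding $N$ gives one summand for each rotation class of words.
Such a class is that of $\omega^j$ for unique $\omega$ and $j$, and has stabilizer $C_j$.
Its summand is the weight $j$ part of $\THH(T_A(N_\omega))$.
\end{proof}

\section{Procyclic Descent}\label{sec-desc}

Here we prove Theorem~\ref{thmB}, with coefficients in any algebra.
The later sections do not depend on this one.

Let $G$ be a profinite group and $R$ a $T(n)$-local commutative ring.
A \emph{$G$-Galois extension} of $R$ is a compatible system of faithful $T(n)$-local $G/U$-Galois extensions $B_U$, indexed by the open normal subgroups.
We put $B=L_{T(n)}\colim B_U$.
For a finite $G/U$-set $X$ let $B(X)=(B_U^X)^{hG/U}$, and extend this to profinite $G$-sets by filtered colimits.
Define
$$\cX_U=\coprod_{\gamma\in G/U}(G/U)/\langle\gamma\rangle,\qquad\cX=\lim_U\cX_U.$$

\begin{defn}
An augmented cosimplicial spectrum $X^{-1}\to X^\bullet$ is \emph{$r$-convergent} if every composite of $r$ consecutive maps in the tower $\{\fib(X^{-1}\to\Tot_sX^\bullet)\}_s$ vanishes on homotopy groups.
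\end{defn}

Such an object is a limit diagram, and its spectral sequence has a horizontal vanishing line at a finite page.
Split objects are $1$-convergent.
For fixed $r$, the condition passes to retracts, sums and filtered colimits.
An extension of an $r$-convergent object by an $r'$-convergent one is $(r+r')$-convergent.

\begin{thm}\label{descent}
Suppose that $R\to B$ is a cover.
There is an integer $r$ such that for every $R$-algebra $D$, the object
$$\K(D)\longrightarrow\K\big(D\otimes_RB(\cX^{\bullet+1})\big)$$
is $r$-convergent after tensoring with $v^{-1}F$.
In particular, its $T(n+1)$-localization is a limit diagram.
\end{thm}

\begin{proof}
Apply Proposition~\ref{principle} to the cover $B\otimes\End(M)$.
This lets us replace $\K(-)$ by $\Kr(-\otimes_RT_R(P))$, for a $B\otimes\End(M)$-module $P$.
We show that for this functor one can take $r=1$.
Since K-theory preserves filtered colimits, it suffices to do so with $\cX_U$ in place of $\cX$, for each $U$.

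As $P$ is a module over $\End(M)$, the Galois condition gives an equivalence of $B_U$-bimodules
$$P\otimes_RB_U\simeq\bigoplus_{\gamma\in G/U}P_\gamma,$$
where the right action on $P_\gamma$ is the left action twisted by $\gamma$.
By Lemmas~\ref{rotation} and~\ref{necklace}, our functor is $T(n+1)$-equivalent to
$$\bigoplus_\omega\Kr\big(-\otimes_RT_{B_U}(P_\omega)\big),$$
where $\omega$ runs over words in $G/U$.

The two actions on $P_\omega$ again differ by a single element $\gamma\in G/U$, the product of the letters of $\omega$.
So $P_\omega$ is linear over $B_U^{h\langle\gamma\rangle}=B(O)$, where $O=(G/U)/\langle\gamma\rangle$.
Hence $B_U\to T_{B_U}(P_\omega)$ is a map of $B(O)$-algebras.
There is a $G$-map $O\to\cX_U$, so the augmented cosimplicial $B(O)$-algebra $B(O\times\cX_U^{\bullet+1})$ is split.
It is the $T(n)$-localization of $B(O)\otimes_RB(\cX_U^{\bullet+1})$.
By Theorem~\ref{purity}(1), each summand therefore gives a split object after tensoring with $v^{-1}F$.
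\end{proof}

\section{Tensor Algebras over Morava K-Theory}\label{sec-free}

The goal of this section is the following theorem, which supplies the Bott stable spectra needed in Theorem~\ref{main}.

\begin{thm}\label{free-ql}
There is an open subgroup $U\subseteq\GG$ such that $V\otimes\K(T_{Q^s}(N))$ is bounded above for every $s\geq1$ and every $E^{hU}$-linear $Q^s$-bimodule $N$.
\end{thm}

As in \cite{HW}, boundedness will follow from the Segal conjecture and the vanishing of the canonical map.
We prove the former for all bimodules, in a uniform way.
The uniformity lets us check the latter on a Postnikov truncation, where the bimodule becomes $e$-linear.

\subsection{Connective Models}

Let $Q'=Q\otimes\End(\Sph\oplus\Sigma\Sph)$ and $\kappa=\tau_{\geq0}Q'$.
The $E$-algebra $Q'$ is Morita equivalent to $Q$.
It has a unit $w$ of degree $1$, and $\pi_0Q'=\FF\times\FF$.
We may thus work with $Q'$ in place of $Q$.

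A \emph{pair} will mean an integer $s\geq 1$ together with a $(Q')^s$-bimodule $N$.
To a pair we attach
$$A=T_{(Q')^s}(N),\qquad\nu=\tau_{\geq0}N,\qquad a=T_{\kappa^s}(\nu),\qquad k_0=\pi_0\kappa^s,\qquad a_0=T_{k_0}(\pi_0N).$$
The ring $k_0$ is a finite product of finite fields, so $\nu$ is projective on either side.
It follows that $a=\tau_{\geq0}A$, that $A=a[w^{-1}]$, and that $a/w=\pi_0a=a_0$.

\begin{lem}\label{to-tc}
If $V\otimes\TC(a)$ and $V\otimes\TC(a_0)$ are bounded above, then so is $V\otimes\K(A)$.
\end{lem}

\begin{proof}
The ring $a_0$ is hereditary, and $\K(a_0)$ agrees with $\K(k_0)$ in nonnegative degrees \cite{Wal}.
So $V\otimes\K(a_0)$ is bounded above, by Quillen's computation for finite fields.
By \cite{DGM}, the maps $\K(a)\to\K(a_0)$ and $\TC(a)\to\TC(a_0)$ have the same fiber.
Thus $V\otimes\K(a)$ is bounded above.

We finish as in \cite{BM}.
The kernel of $\Perf(a)\to\Perf(A)$ is generated by $a/w=a_0$.
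Since $a_0$ is hereditary, this kernel has a bounded t-structure whose heart consists of the finitely presented $a_0$-modules.
By the theorem of the heart \cite{Bar}, its K-theory agrees with $\K(a_0)$ in nonnegative degrees.
\end{proof}

\subsection{The Segal Conjecture}

A tower of spectra is \emph{pro-null} if each term receives a null map from some later term.

\begin{prop}\label{segal}
Given any set of pairs, let $X$ be the sum over this set of the spectra $\THH(a)$, or of the spectra $\THH(a_0)$.
\begin{enumerate}
\item The Frobenius $V\otimes X\to V\otimes X^{tC_p}$ has bounded above fiber.
\item The tower of spectra $\{V\otimes(\tau_{>c}X)^{tC_p}\}_c$ is pro-null.
\end{enumerate}
\end{prop}

\begin{proof}
We use the Frobenius with coefficients \cite{KMN}.
Consider a family of connective rings $b_i$ and uniformly bounded below $b_i$-bimodules $P_i$.
It gives a map
$$\varphi\colon\bigoplus_i\THH(b_i;P_i)\longrightarrow Y^{tC_p},\qquad Y=\bigoplus_i\THH(b_i;P_i^{\otimes_{b_i}p}).$$
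Call the family \emph{good} if $\varphi$ has bounded above fiber and $\{(\tau_{>c}Y)^{tC_p}\}_c$ is pro-null.
We need two formal properties.

First, the fiber of $\varphi$ and the pro-spectrum $\{(\tau_{>c}Y)^{tC_p}\}_c$ are exact functors of the family $(P_i)$.
Indeed, a cofiber sequence of bimodules induces a finite filtration on $Y$, whose intermediate layers are induced $C_p$-spectra.
The functor $Y\mapsto\{\tau_{>c}Y\}_c$ to pro-objects is exact, and it preserves induced spectra.
So good families are closed under shifts, extensions and retracts, and both functors commute with $V\otimes-$.

Second, suppose $P=P'\otimes_{b'}P''$ for a $(b,b')$-bimodule $P'$ and a $(b',b)$-bimodule $P''$.
Rotating the cyclic bar construction identifies $Y$ and $\varphi$ for $(b,P)$ with those for $(b',P''\otimes_bP')$.

We now show in four steps that families of \emph{discrete} bimodules are good.
We omit the index $i$.

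\emph{Step 1: $b=\FF_p$.}
Here $P$ is a sum of copies of $\FF_p$.
So $Y$ is the sum of an induced spectrum and copies of $\THH(\FF_p)$, one for each basis element of $P$.
Recall from \cite[\S IV.4]{NS} that $\pi_*\THH(\FF_p)=\FF_p[\mu]$, and that the Frobenius inverts $\mu$.
Moreover, $\mu$ lifts to a class in $\pi_2\THH(\FF_p)^{hS^1}$ whose canonical image in $\THH(\FF_p)^{tC_p}$ is zero.
Each step of the Whitehead tower of a sum of copies of $\THH(\FF_p)$ is multiplication by $\mu$, and is thus null on Tate constructions.
So the tower is pro-null.
The Tate construction commutes with sums of uniformly bounded spectra, so it also commutes with this sum.
Hence $\varphi$ is a sum of copies of the Frobenius of $\THH(\FF_p)$.

\emph{Step 2: $b=k_0$.}
As $k_0$ is separable over $\FF_p$, the bimodule $P$ is a retract of $k_0\otimes_{\FF_p}P$.
Rotation reduces this to Step 1.

\emph{Step 3: $b=a_0$.}
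There is an exact sequence of bimodules
$$0\to a_0\otimes_{k_0}\pi_0N\otimes_{k_0}P\to a_0\otimes_{k_0}P\to P\to0.$$
Rotation reduces the first two terms to Step 2.

\emph{Step 4: $b=a$.}
Writing $P=a_0\otimes_{a_0}P$, rotation replaces $P$ by the $a_0$-bimodule $P\otimes_aa_0$.
Since $a_0=a/w$, its homotopy groups lie in degrees $0$ and $2$.
So Step 3 applies.

Step 3 proves the proposition for $a_0$.
Finally, $V\otimes A=0$, so $V\otimes a\simeq\Sigma^{-1}V\otimes\tau_{<0}A$.
Its homotopy groups therefore lie in a finite range that depends only on $V$.
By Step 4, the family of bimodules $V\otimes a$ is good.
\end{proof}

\subsection{Nilpotence of the Euler Class}

Let $\lambda$ be the standard representation of the circle.
For a spectrum $Y$ with a circle action, let $\alpha\colon S^{-\lambda}\otimes Y\to Y$ be the Euler class.
Its cofiber is the coinduced spectrum $Y^{S^1_+}$.
So an equivariant map into $Y$ lifts along $\alpha$ exactly when its underlying map is null.
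We let the circle act on $C_p$-Tate constructions through $S^1\cong S^1/C_p$.

\begin{lem}\label{criterion}
Let $X$ be a bounded below $p$-complete cyclotomic spectrum whose Frobenius has bounded above fiber.
If $\alpha^m$ is null on $X^{tC_p}$ for some $m$, then $\TC(X)$ is bounded above.
\end{lem}

\begin{proof}
By \cite{NS}, $\TC(X)$ is the fiber of $\varphi-\mathrm{can}\colon X^{hS^1}\to(X^{tC_p})^{hS^1}$.
Here $\varphi$ is an isomorphism in high degrees, so it suffices to show that $\mathrm{can}$ vanishes in high degrees.

Let $W=S(m\lambda)_+$.
By hypothesis, $W\otimes X^{tC_p}\to X^{tC_p}$ has an equivariant section.
Both $\varphi$ and $W\otimes\varphi$ have bounded above fibers.
Hence $(W\otimes X)^{hS^1}\to X^{hS^1}$ is surjective in high degrees.
But $(W\otimes X)^{tC_p}=0$, so $\mathrm{can}$ vanishes on the image.
\end{proof}

\begin{lem}\label{linear}
There is an integer $m$ with the following property.
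Let $b$ be a connective $e$-algebra whose homotopy groups are $\mm$-power torsion, and let $0\leq c\leq\infty$.
Then $\alpha^m$ is null on $V\otimes(\tau_{\leq c}\THH(b))^{tC_p}$.
\end{lem}

\begin{proof}
Let $\bar e$ be the connective cover of the Lubin--Tate spectrum over $\overline{\FF}_p$.
It receives a ring map from the ring $\BPn$ of Theorem~\ref{hw} \cite[\S5]{BHLS}.
By the trace, the unit of $\THH(\bar e)$ then factors equivariantly through $\K(\BPn)$, with the trivial action.
Thus, for any equivariant $\THH(\bar e)$-module $X$, the spectrum $V\otimes X$ is an equivariant retract of $V\otimes\K(\BPn)\otimes X$.

By Theorem~\ref{hw}, $V\otimes\K(\BPn)$ has a finite filtration whose layers are $\FF_p$-modules.
Let $m$ be its length.
Then $V\otimes X^{tC_p}$ is a retract of an $m$-step extension of equivariant modules over $\FF_p^{hC_p}$.
On such modules $\alpha$ is null, because the Euler class of $\lambda^{\otimes p}$ vanishes in $H^2(BS^1;\FF_p)$.
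So $\alpha^m$ is null on $V\otimes X^{tC_p}$.

Now let $\Sph'$ be the spherical Witt vectors of $\overline{\FF}_p$.
Being $\mm$-power torsion, $b\otimes\Sph'$ is an algebra over the $\mm$-completion of $e\otimes\Sph'$.
This completion is a finite product of copies of $\bar e$.
Hence $\tau_{\leq c}\THH(b\otimes\Sph')$ is an equivariant $\THH(\bar e)$-module.
It has $\tau_{\leq c}\THH(b)$ as an equivariant retract, by means of a unital map $\THH(\Sph')\to\Sph'\to\Sph_p$.
\end{proof}

\subsection{The Quillen--Lichtenbaum Property}

\begin{lem}\label{approx}
For every $c\geq0$ there is an open subgroup $U\subseteq\GG$ such that, for every pair with $N$ linear over $E^{hU}$, the $\kappa^s$-bimodule $\tau_{\leq c}\nu$ admits an $e$-linear structure.
\end{lem}

\begin{proof}
Splitting $N$ into its $s^2$ components, we may assume $s=1$.
Consider the rings
$$\Lambda'=\tau_{\leq c}(\kappa\otimes\kappa^{\op}),\qquad\Lambda=\tau_{\leq c}(\kappa\otimes_e\kappa^{\op}),\qquad\Lambda_U=\tau_{\leq c}\tau_{\geq0}(Q'\otimes_{E^{hU}}Q'^{\op}).$$
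The $\Lambda'$-module $\tau_{\leq c}\nu$ is restricted from $\Lambda_U$.
So it suffices to find a ring map $\Lambda\to\Lambda_U$ under $\Lambda'$.

The map $\colim_UE^{hU}\to E$ is a $K(n)$-equivalence of $L_n$-local rings \cite{DH}.
Therefore
$$\colim_U\Lambda_U\simeq\tau_{\leq c}\tau_{\geq0}(Q'\otimes_EQ'^{\op}),$$
which receives a map from $\Lambda$ under $\Lambda'$.
This map factors through some $\Lambda_U$, provided that $\Lambda$ and $\Lambda'$ are compact among $c$-truncated connective rings.
Both have finite homotopy groups, so their truncated tensor powers are compact among $c$-truncated connective spectra.
In this truncated setting, a space of ring maps is a finite limit of spaces of maps out of tensor powers.
This gives the compactness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{free-ql}]
Suppose the theorem fails, and choose a counterexample for each open subgroup $U$.
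Let $m$ be as in Lemma~\ref{linear}.
Apply Proposition~\ref{segal}(2) to this set of pairs.
We obtain a single integer $c\geq 0$ such that, for each of the chosen pairs, the equivariant map
$$Y_c=V\otimes(\tau_{>c}\THH(a))^{tC_p}\longrightarrow Y=V\otimes\THH(a)^{tC_p}$$
is a composite of $m+1$ maps whose underlying maps are null.
It therefore lifts along $\alpha^{m+1}$.

Take $U$ as in Lemma~\ref{approx} for this $c$, and consider the counterexample chosen for $U$.
Then $b=T_{\kappa^s}(\tau_{\leq c}\nu)$ is an $e$-algebra, and $a\to b$ induces an equivalence on $\tau_{\leq c}\THH$.
By Lemma~\ref{linear}, $\alpha^m$ is null on $Y/Y_c$.
So $\alpha^m\colon S^{-m\lambda}\otimes Y\to Y$ factors through $Y_c$, and hence through $\alpha^{m+1}$.
That is,
$$\alpha^m=\alpha^m\circ f$$
for an endomorphism $f$ of $S^{-m\lambda}\otimes Y$ that factors through $\alpha$.
The underlying map of $f$ is null, so $1-f$ is invertible.
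Thus $\alpha^m$ is null on $Y$.

By Proposition~\ref{segal}(1) and Lemma~\ref{criterion}, $V\otimes\TC(a)$ is bounded above.
The same holds for $a_0=\pi_0b$, to which Lemma~\ref{linear} applies with $c=\infty$.
Lemma~\ref{to-tc} now shows that $V\otimes\K(A)$ is bounded above, a contradiction.
\end{proof}

\section{Bott Stability}\label{sec-main}

We now prove Theorem~\ref{thmA}.
Theorem~\ref{free-ql} applies only over $E^{hU}$, so we begin by showing that Bott stability can be checked after this base change.

\subsection{Finite Galois Extensions}

For an $L_n$-local ring $D$, let $\cM(D)\subseteq\Perf(D)$ be the thick subcategory generated by $D\otimes M$.
It consists of the compact $K(n)$-local $D$-modules, so it depends only on $L_{K(n)}D$.

\begin{lem}\label{mono}
$\K(D)$ is Bott stable if and only if $\K(\cM(D))$ is.
\end{lem}

\begin{proof}
The cofiber of $\K(\cM(D))\to\K(D)$ is $\K(L_{n-1}^fD)$.
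It is a module over $\K(L_{n-1}^f\Sph)$, which is $T(n+1)$-acyclic by Theorem~\ref{purity}(1).
So it is Bott stable.
\end{proof}

\begin{prop}\label{galois}
Let $D$ be an $L_n$-local ring, and let $U\subseteq S_1$ be open and normal in $\GG$.
If $\K(D\otimes E^{hU})$ is Bott stable, then so is $\K(D)$.
\end{prop}

\begin{proof}
Let $C$ be the $p$-Sylow subgroup of $\mathrm{Gal}(\FF/\FF_p)$.
The chain
$$\GG\supseteq S\rtimes C\supseteq S\supseteq S_1\supseteq U$$
gives four $K(n)$-local Galois extensions.
Let $B\to B'$ be one of them.
By Lemma~\ref{mono}, it suffices to treat a $B$-algebra $D$ and to descend Bott stability from $\cM(D')$, where $D'=D\otimes_BB'$.

In the second and fourth steps the Galois group $H$ is a $p$-group.
Galois descent gives $\cM(B')_{hH}\simeq\cM(B)$.
By \cite[Theorem C]{CMNN}, $\LT\K$ commutes with orbits by finite $p$-groups on $L_n^f$-local categories.
Hence
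$$\K(\cM(B'))_{hH}\longrightarrow\K(\cM(B))\longrightarrow\K(B)$$
is a $T(n+1)$-equivalence.
Filter the source by the skeleta $Z_q$ of the bar construction.
The map $\K(D)\otimes Z_q\to\K(D)$ factors through the $q$-skeleton of $\K(\cM(D'))_{hH}$, which is Bott stable.
So Lemma~\ref{retract} applies.

In the first and third steps the degree $r$ is prime to $p$.
We show that the endofunctor $B'\otimes_B-$ of $\cM(D)$ acts as $r$ on K-groups.
Then $\K(\cM(D))$ is $p$-locally a retract of $\K(\cM(D'))$, and we are done.

Let $\{M_i\}$ be a tower of generalized Moore spectra of type $n$ under $\Sph$, as in \cite[\S4]{HoS}.
We may take them to be rings \cite{Bur}.
We claim that $\pi_*(B'\otimes M_i)$ contains $r$ classes of even degree which form a basis of $\pi_*(E\otimes_BB'\otimes M_i)$ over $\pi_*(E\otimes M_i)$.
In the first step this is clear, since $B'$ is free over $B$.
In the third step, let $u\in\pi_2E$ be a unit on which $\FF_{p^n}^\times$ acts by a faithful character.
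For $l\gg0$, the class $u^{p^l}\in\pi_*(E\otimes M_i)$ is $S_1$-invariant.
After increasing $l$, it survives the descent spectral sequence, by the Leibniz rule and the horizontal vanishing line.
Its powers $u^{jp^l}$ for $0\leq j<r$ realize every character of $\FF_{p^n}^\times$, which proves the claim.

Let $\cM_i$ be the stable category of objects $X\in\cM(D)$ equipped with a retraction of $X\to M_i\otimes X$.
For $X\in\cM(D)$, the map $X\to\{M_i\otimes X\}_i$ is a pro-equivalence.
It follows that $\colim_i\cM_i\simeq\cM(D)$.
On $\cM_i$, the classes above define a natural map
$$\bigoplus_{j=1}^r\Sigma^{2n_j}X\longrightarrow B'\otimes_B(M_i\otimes X)\longrightarrow B'\otimes_BX.$$
After base change to $E$, it is given by an invertible matrix over $\pi_*E$, so it is an equivalence.
Every class in $\K_*(\cM(D))$ comes from some $\cM_i$, and is therefore multiplied by $r$.
\end{proof}

\subsection{Quasi-Finite Rings}

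\begin{defn}\label{def-qf}
An $L_n$-local commutative ring $R$ is \emph{quasi-finite} if, for some finite field $\FF$ and some $s$, there is a map of commutative rings $R\to E^s$ that is a cover.
\end{defn}

\begin{example}
The map $L_n\Sph\to E$ is descendable by the Hopkins--Ravenel theorem (see \cite{Mat}).
So $L_n\Sph$ and $\Sph_{K(n)}$ are quasi-finite.
For a closed subgroup $H\subseteq\GG$, base change gives a cover $E^{hH}\to C^0(\GG/H;E)$.
A continuous section of $\GG\to\GG/H$ factors this cover through $E$, so $E^{hH}$ is quasi-finite.
Finite products of such rings account for all finite Galois extensions of $\Sph_{K(n)}$ \cite{Mat}, and for $L_{K(2)}\mathrm{TMF}$.
In particular, $\mathrm{TMF}_{(p)}$ is quasi-finite for $n=2$.
\end{example}

\begin{example}
If $R$ is quasi-finite and $R'\to R$ is a cover by a map of $L_n$-local commutative rings, then $R'$ is quasi-finite.
This applies to square-zero extensions of $R$, and to $R^X$ for a connected finite complex $X$.
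By Tate vanishing, it also applies to $R^{hG}$ for any action of a finite group on a $K(n)$-local $R$.
\end{example}

Recall that an $R$-algebra $D$ is \emph{proper} if it is perfect over $R$, and \emph{smooth} if it is perfect over $D^{\op}\otimes_RD$.

\begin{thm}\label{main}
Let $R$ be quasi-finite, and let $D$ be a smooth and proper $R$-algebra.
Then $\K(D)$ is Bott stable.
Consequently, there is an integer $k$ such that for all $j\gg0$ we have
$$F_j\K(D)\cong v^{-1}F_j\K(D)\oplus\ker\big(v^k\colon F_j\K(D)\to F_{j+kd}\K(D)\big).$$
\end{thm}

\begin{proof}
Take $U$ as in Theorem~\ref{free-ql}, and shrink it so that it is normal and contained in $S_1$.
By Proposition~\ref{galois}, we may replace $R$ and $D$ by their tensor products with $E^{hU}$.
As an $E^{hU}$-algebra, $L_{K(n)}(E\otimes E^{hU})$ is a finite product of copies of $E$.
So we may assume that the cover $R\to E^s$ is a map of $E^{hU}$-algebras.

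We apply Section~\ref{sec-res} to the cover $R\to B=Q^s$.
For a $B$-module $P$, the bimodule $P\otimes_RB$ is $R$-linear, and hence $E^{hU}$-linear.
By Lemma~\ref{rotation}, Theorem~\ref{free-ql} and Lemma~\ref{bott-basic}, the spectrum
$$\Kr(T_R(P))\simeq\Kr\big(T_B(P\otimes_RB)\big)$$
is Bott stable.
By Proposition~\ref{principle}, the $\K(R)$-modules $Z_q(R)$ are then Bott stable, and their colimit is $T(n+1)$-equivalent to $\K(R)$.
Lemma~\ref{retract}, applied to the unit, shows that $\K(R)$ is Bott stable.
Hence so is $\K(T_R(P))$ for every $B$-module $P$.

We turn to $D$.
Since $D$ is proper, the tensor product over $D$ gives a pairing
$$\K(D)\otimes\K(D^{\op}\otimes_RA)\longrightarrow\K(A),$$
natural in the $R$-algebra $A$.
Since $D$ is smooth, the diagonal bimodule defines a class $z\in\K_0(D^{\op}\otimes_RD)$.
Pairing with $z$ is the identity of $\K(D)$.
Put
$$Z=\K(D^{\op}\otimes_RD),\qquad Z_q=\sk_q\K(D^{\op}\otimes_RA_\bullet(D)).$$
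By Lemma~\ref{resolution}, $\colim Z_q\to Z$ is a $T(n+1)$-equivalence.
The map $\K(D)\otimes Z_q\to\K(D)$ factors through $\sk_q\K(A_\bullet(D))$, which is Bott stable by the previous paragraph.
So $\K(D)$ is Bott stable by Lemma~\ref{retract}.
The decomposition follows from Lemma~\ref{bott-basic}.
\end{proof}

\end{document}
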